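\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Eo}{\mathbb E_{\otimes}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Post}{\operatorname{Post}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\PRGG}{\mathbb P_{\operatorname{RGG}}}
\newcommand{\PER}{\mathbb P_{\operatorname{ER}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\,\mathrm d}

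\begin{document}

\title{The Detection Threshold and Critical Window for Random Geometric Graphs down to Constant Average Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the spherical random geometric graph (RGG), $n$ vertices receive independent uniform positions on $\Sph$, and two vertices are adjacent when their inner product is above a threshold calibrated to edge density $p$. The detection threshold conjecture asserts that this graph is indistinguishable from $G(n,p)$ when $d\gg(nh(p))^3$, where $h$ is the binary entropy. It was recently proved for average degrees that grow polynomially in $n$. We prove it whenever $np$ and $n(1-p)$ are bounded away from zero, by showing that the Kullback--Leibler divergence is $O((nh(p))^3/d)$. This includes the original conjecture of Bubeck, Ding, Eldan, and R\'acz that the threshold at constant average degree is $d\asymp\log^3n$. For $p\to0$ we also find the exact asymptotics of the divergence and the limiting total variation distance in the critical window. The limit is Gaussian for diverging degrees and Poisson for constant degrees.

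The main ingredient is a bound on the posterior of a single latent point that holds uniformly over the locations of any number of pinned points. This uniformity allows a direct induction on the number of vertices.
\end{abstract}

\tableofcontents

\section{Introduction}

A random geometric graph (RGG) records which pairs in a cloud of hidden points are close. As the dimension of the cloud grows, the dependence between edges weakens, until the graph can no longer be told apart from one with independent edges. This paper locates that transition for the hard-threshold model on the sphere.

Let $x_1,\dots,x_n$ be independent uniform points of $\Sph$, and let $\tau=\tau(d,p)$ solve $\Prob(\ip{x_1}{x_2}\ge\tau)=p$. Join $i$ and $j$ when $\ip{x_i}{x_j}\ge\tau$, and call the law of the resulting graph $\PRGG$. We compare it with the law $\PER$ of $G(n,p)$. The smallest total error of a test between the two is $1-\TV(\PRGG,\PER)$.

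Write $h(p)=p\log\frac1p+(1-p)\log\frac1{1-p}$. Signed triangles detect the geometry when $d\ll(nh(p))^3$ \cite{BDER,LMSY}. Bubeck, Ding, Eldan, and R\'acz \cite{BDER} proved that this is optimal for constant $p$. They conjectured that it is also optimal for $p=c/n$, where the threshold reads $d\asymp\log^3n$. Liu, Mohanty, Schramm, and Yang \cite{LMSY} extended the conjecture to the intermediate densities. After earlier progress in \cite{BBN}, detection is known to be impossible in the following cases:
\begin{itemize}
\item $d\gg\log^{36}n$ for $p=\Theta(1/n)$, and $d\gg n^3p^2\operatorname{polylog}(n)$ in general \cite{LMSY};
\item $d\gg(nh(p))^3$ and $d\ge(1+\epsilon)n$, by Du, Mao, Sun, Wu, and Xu \cite{DMSWXa}, which gives the conjecture for $p\gtrsim n^{-2/3}/\log n$ (Hunter, Milojevi\'c, and Sudakov \cite{HMS} independently treated $n^{-1/5}\operatorname{polylog}(n)\le p\le1/3$);
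\item $d\gg(nh(p))^3$ and $n^{-1+\epsilon}\le p=o(1)$ for a fixed $\epsilon>0$, in a second paper of Du, Mao, Sun, Wu, and Xu \cite{DMSWXb}.
\end{itemize}
These results leave the conjecture open for all average degrees $np=n^{o(1)}$, including the case in which it was first posed. Our main theorem settles it.

\begin{theorem}[Main result]\label{thm:main}
For every $\epsilon>0$ there are $C$ and $n_0$ such that the following holds. If $n\ge n_0$, $\min\{p,1-p\}\ge\epsilon/n$, and $d\ge\epsilon\,(nh(p))^2\log n$, then
\[
\KL(\PRGG\|\PER)\le C\,\frac{(nh(p))^3}{d}\,.
\]
In particular, $\TV(\PRGG,\PER)\to0$ whenever $\min\{p,1-p\}\ge\epsilon/n$ and $d\gg(nh(p))^3$.
\end{theorem}

The last assertion follows from Pinsker's inequality and $nh(p)\gtrsim\log n$. The bound remains valid at the threshold itself, and for sparse graphs the argument also identifies the constant.

\begin{theorem}[Exact divergence]\label{thm:kl}
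In the setting of Theorem~\ref{thm:main}, suppose that $p\to0$, and that either $d\gg(nh(p))^2\log n$ or $np=O(1)$. Then
\[
\KL(\PRGG\|\PER)=(1+o(1))\,\frac{(np)^3}{6}\,(se^s-e^s+1)\,,\qquad s\triangleq\frac{(2\log(1/p))^{3/2}}{\sqrt d}\,.
\]
\end{theorem}

\begin{theorem}[Critical window]\label{thm:window}
Suppose that $p\to0$ and $(nh(p))^3/d\to c\in(0,\infty)$.
\begin{enumerate}
\item[(i)] If $np\to\infty$, then $\TV(\PRGG,\PER)\to\TV\big(N(\sqrt{4c/3},1),N(0,1)\big)=\operatorname{erf}(\sqrt{c/6})$.
\item[(ii)] If $np\to\lambda_0\in(0,\infty)$, then $\TV(\PRGG,\PER)\to\TV\big(\Poi(e^{s_0}\lambda_0^3/6),\Poi(\lambda_0^3/6)\big)$, where $s_0=\sqrt{8c/\lambda_0^3}$.
\end{enumerate}
An asymptotically optimal test thresholds the signed triangle count in case (i), and the triangle count in case (ii).
\end{theorem}

For constant $p$, the critical window was determined by Mao and Wee \cite{MW}. Theorem~\ref{thm:window} is the counterpart for vanishing $p$.

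\begin{remark}
The hypothesis $np\gtrsim1$ cannot be dropped from the conjecture. Take $c=\lambda_0$ in Theorem~\ref{thm:window}(ii) and let $\lambda_0\downarrow0$. The two Poisson means tend to $\infty$ and $0$. A diagonal argument therefore gives sequences with $np\to0$ and $d\gg(nh(p))^3$ along which $\TV(\PRGG,\PER)\to1$.
\end{remark}

\subsection{Notations}

We assume the hypotheses of Theorem~\ref{thm:main} throughout. We also take $p\le1/2$; the other case is handled in Section~\ref{sec:complete}. Put
\[
\lambda=np,\quad L=\log\frac1p,\quad q=\frac p{1-p},\quad\theta=\frac{\lambda L}{\sqrt d},\quad\Lambda=\log(nd),\quad\delta=(nd)^{-10}.
\]
Constants $C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $\epsilon$, and $n$ is large in terms of $\epsilon$. Since $nh(p)\asymp\lambda L\gtrsim\log n$, we have $d\gtrsim\log^3n$ and
\begin{equation}\label{eq:params}
L\lesssim\Lambda\lesssim d^{1/3},\qquad\theta L^{1/2}\lesssim1,\qquad\theta L^{1/4}\lesssim(\log n)^{-1/4},\qquad n^5\delta=o(p\theta^2L).
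\end{equation}
Integrals and norms $\|\cdot\|_r$ on $\Sph$ refer to the uniform probability measure. We write
\[
A(x,z)=\one\{\ip xz\ge\tau\},\qquad f(x,z)=A(x,z)/p-1,\qquad A_{ij}=A(x_i,x_j),
\]
and $G_m$ for the graph on the first $m$ vertices. The kernel $f$ has mean zero in each variable.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The argument has three parts.
\begin{itemize}
\item Section~\ref{sec:KL} expands the likelihood ratio of the neighborhood of one vertex, as in \cite{MWX,DMSWXa,DMSWXb}. The coefficients are posterior means of \textbf{local interaction functions}.
\item Section~\ref{sec:local} bounds these functions up to order $\log(nd)$, both in $L^2$ and in a norm that acts as a supremum outside a rare set.
\item Section~\ref{sec:post} bounds posterior means in terms of these two norms, in a model with \textbf{pinned points}. This is the main new step.
\end{itemize}

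\subsection{KL expansion}\label{sec:KL}

Fix $0\le m\le n$ and let $X=(x_1,\dots,x_m)$. Let $x_0$ be a further independent uniform point, with neighborhood $S=(A(x_0,x_j))_{j\le m}$. Conditionally on $x_0$, the vector $S$ has law $Q=\operatorname{Bern}(p)^{\otimes m}$. We write $\Eo$ for expectation when $S\sim Q$ is instead drawn \emph{independently} of $X$. Put $\chi_j=(S_j-p)/(1-p)$, and $\chi_J=\prod_{j\in J}\chi_j$ for $J\subseteq[m]$. Under $Q$ the $\chi_J$ are orthogonal, with second moments $q^{|J|}$. Checking one coordinate at a time gives
\begin{equation}\label{eq:indicator}
\one\{A(x,x_j)=S_j\text{ for all }j\le m\}=Q(S)\prod_{j\le m}\big(1+\chi_jf(x,x_j)\big).
\end{equation}
For bounded $\phi:\Sph\to\mathbb R$, define
\[
B_t\phi(x_1,\dots,x_t)=\int\phi(x)\prod_{j=1}^tf(x,x_j)\dd x\,,\qquad\eta_t=B_t1 .
\]
These functions are symmetric and have mean zero in each variable, and $\eta_1=0$. Up to normalization, the $\eta_t$ are the local interaction functions of \cite{DMSWXa}.

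Given a $\sigma$-field $\cG\subseteq\sigma(X)$, set
\[
N_\phi=\sum_{J\subseteq[m]}\chi_J\,\E[B_{|J|}\phi(x_J)\mid\cG]\,,\qquad\ell=N_1 .
\]
By \eqref{eq:indicator}, $\E[\phi(x_0)\Psi]=\Eo[N_\phi\Psi]$ for every bounded $\Psi$ that is measurable with respect to $(\cG,S)$. Hence $\ell$ is the conditional density of $S$ given $\cG$ with respect to $Q$, and
\begin{equation}\label{eq:bayes}
\E[\phi(x_0)\mid\cG,S]=N_\phi/\ell\,,\qquad|N_\phi|\le\|\phi\|_\infty\,\ell\,.
\end{equation}

Let $\Phi(v)=(1+v)\log(1+v)-v$, so that $0\le\Phi(v)\le v^2$ for $v\ge-1$. The chain rule gives
\begin{equation}\label{eq:chain}
\KL(\PRGG\|\PER)=\sum_{m=1}^{n-1}I_m\,,\qquad I_m=\Eo\Phi(\ell-1)\quad\text{with }\cG=\sigma(G_m).
\end{equation}
As in \cite{DMSWXb}, we discard atypically large degrees. Let $\Delta=2\lambda+10\Lambda$ and $\cE=\{\sum_jS_j\le\Delta\}$. Then $Q(\cE^c)\le e^{(e-1)\lambda-\Delta}\le\delta$. Since $\ell\le p^{-n}$, we have $\Phi(\ell-1)\le nL\ell+1$. Moreover $\Eo[\ell\one_{\cE^c}]=Q(\cE^c)$, so
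\begin{equation}\label{eq:Im}
0\le I_m-\Eo[\Phi(\ell-1)\one_\cE]\le(nL+1)\delta\,.
\end{equation}

\subsection{Estimates on local interaction functions}\label{sec:local}

Define a norm on $L^2(\Sph)$ by
\[
\|g\|_*=\inf\big\{\|g'\|_\infty+p^{-1}\|g-g'\|_2:\ g'\text{ bounded}\big\}.
\]
It satisfies $\|g\|_2\le\|g\|_*\le\min\{\|g\|_\infty,p^{-1}\|g\|_2\}$. Let $g^\flat$ be $g$ clipped to the interval $[-\|g\|_*,\|g\|_*]$. Clipping gives the best $L^2$ approximation subject to a bound on the supremum, so
\begin{equation}\label{eq:clip}
|g^\flat|\le|g|,\qquad\|g^\flat\|_\infty\le\|g\|_*,\qquad\|g-g^\flat\|_2\le p\|g\|_*\,.
\end{equation}
The \emph{section} of a function $F(x_1,\dots,x_t)$ is the random function $g=F(\cdot,x_2,\dots,x_t)$.

\begin{theorem}\label{thm:local}
There is an integer $t_0$ with $2\le t_0\lesssim\Lambda$ such that the following holds for every bounded $\phi$.
\begin{enumerate}
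\item[(a)] For $1\le t\le t_0$, the section $g$ of $B_t\phi$ satisfies
\[
\E\|g\|_2^2\le\Big(\frac{CtL^2}d\Big)^{t/2}\|\phi\|_2^2\,,\qquad\E\|g\|_*^2\le\Big(\frac{CtL^3}d\Big)^{t/2}\|\phi\|_2^2\,.
\]
\item[(b)] For every $m\le n$, we have $\Eo\big[\big(\sum_{|J|>t_0}\chi_JB_{|J|}\phi(x_J)\big)^2\one_\cE\big]\le\delta\|\phi\|_2^2$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:local}. Write $\Post(F)=\E[(\E[F(x_1,\dots,x_t)\mid\cG])^2]$, and suppose that $\cG$ is invariant under permutations of $x_1,\dots,x_m$. Split $N_\phi$ at $|J|=t_0$. For the lower part use orthogonality and $\binom mtq^t\le(2\lambda)^t/t!$. For the upper part use Jensen's inequality and Theorem~\ref{thm:local}(b). This yields
\begin{equation}\label{eq:parseval}
\Eo\Big[\Big(N_\phi-\int\phi\Big)^2\one_\cE\Big]\le2\sum_{t=1}^{t_0\wedge m}\frac{(2\lambda)^t}{t!}\Post(B_t\phi)+2\delta\|\phi\|_2^2\,.
\end{equation}

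\subsection{Posterior bounds with pinned points}\label{sec:post}

Let $Y=(y_1,\dots,y_k)$ be \emph{arbitrary deterministic} points of $\Sph$, which we call pins. Let $\cG_{m,Y}$ be the $\sigma$-field generated by $G_m$ and by the adjacencies $A(x_i,y_j)$ for $1\le i\le m$ and $j\le k$. It is permutation invariant. Note that the pair $(\cG_{m,Y},S)$ does not record the adjacencies between $x_0$ and the pins.

\begin{theorem}\label{thm:post}
There is a constant $K=K(\epsilon)$ such that the following holds for all $0\le m\le n$, all $k\ge0$, and all $Y\in(\Sph)^k$, with $\cG=\cG_{m,Y}$.
\begin{enumerate}
\item[(a)] For every bounded $\phi$,
\[
\Var\big(\E[\phi(x_0)\mid\cG,S]\big)\le K(k+1)p\,\|\phi\|_2\|\phi\|_\infty\,.
\]
\item[(b)] If $1\le t\le m$, and $F(x_1,\dots,x_t)$ is bounded and has mean zero in $x_1$, then its section $g$ satisfies
\[
\Post(F)\le(k+t)p\;\E\big[2K\|g\|_2\|g\|_*+18\|g\|_*^2\big].
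\]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} needs only part (b) with $k=0$. The pins are there to make the induction in Section~\ref{sec:posterior} close.

\subsection{Completing the proof of Theorem~\ref{thm:main}}\label{sec:complete}

Take $\cG=\sigma(G_m)$. Theorems~\ref{thm:local}(a) and~\ref{thm:post}(b), with $\|g\|_2\le\|g\|_*$, give
\begin{equation}\label{eq:terms}
\frac{(2\lambda)^t}{t!}\Post(\eta_t)\le p\,\frac{t^{1+t/2}}{t!}\,(C\theta L^{1/2})^t\,,\qquad2\le t\le t_0\wedge m\,.
\end{equation}
The series $\sum_{t\ge1}t^{1+t/2}z^t/t!$ is entire, $\theta L^{1/2}$ is bounded, and $\eta_1=0$. Therefore \eqref{eq:Im}, \eqref{eq:parseval} with $\phi=1$, and \eqref{eq:params} give $I_m\lesssim p\theta^2L$. By \eqref{eq:chain},
\[
\KL(\PRGG\|\PER)\lesssim np\theta^2L=\frac{(\lambda L)^3}d\asymp\frac{(nh(p))^3}d\,.
\]

If $p>1/2$, pass to the complementary graph, which does not change the divergence. Up to a null set its adjacency kernel is $A(-x,z)$, where $A$ is the kernel of density $1-p$. Replacing $A(x,z)$ by $A(-x,z)$ turns $B_t\phi$ into $B_t[\phi(-\,\cdot)]$, so Theorem~\ref{thm:local} still holds. The rest of Sections~\ref{sec:main} and~\ref{sec:posterior} uses only that the kernel is symmetric and $\{0,1\}$-valued, with the same integral in $z$ for every $x$. The proof thus applies unchanged. \qed

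\section{Analysis of the posterior}\label{sec:posterior}

\subsection{Revealing a rare observation}

The following lemma bounds the effect of revealing whether a point is adjacent to a pin.

\begin{lemma}\label{lem:reveal}
Let $\cF$ be a $\sigma$-field, let $Z$ be a random vector with finitely many values, and let $U=\{Z\ne0\}$. For a random variable with $|\xi|\le b$, put $\bar\xi=\E[\xi\mid\cF]$ and $\hat\xi=\E[\xi\mid\cF,Z]$. Then
\[
\Var(\hat\xi)\le\Var(\bar\xi)+4b\,\E\big[(|\xi|+|\bar\xi|)\one_U\big].
\]
\end{lemma}

\begin{proof}
Let $w=\hat\xi-\bar\xi$. Then $\E[w\mid\cF]=0$ and $\Var(\hat\xi)=\Var(\bar\xi)+\E w^2$. On $U^c$, the variable $w$ agrees with an $\cF$-measurable variable $w_0$. Hence
\[
\E[|w|\one_{U^c}]=\E[\operatorname{sgn}(w_0)w\one_{U^c}]=-\E[\operatorname{sgn}(w_0)w\one_U]\le\E[|w|\one_U].
\]
It follows that $\E w^2\le2b\,\E|w|\le4b\,\E[|w|\one_U]$. Finally, $\E[|\hat\xi|\one_U]\le\E[|\xi|\one_U]$ by Jensen's inequality.
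\end{proof}

\subsection{Induction on the number of unpinned points}

\begin{proof}[Proof of Theorem~\ref{thm:post}]
We induct on $m$, for all $k$ and $Y$ at once. The constant $K$ is chosen in Step 2 and does not depend on $m$, $k$, or $Y$. For $m=0$, the variance in (a) is zero and (b) is vacuous. Let $m\ge1$, and assume (a) for all smaller values.

\paragraph{Step 1: proof of (b).}
By Jensen's inequality, revealing $x_2,\dots,x_t$ can only increase $\Post(F)$. Condition on these points and append them to $Y$, obtaining a list $Y'$ of $k+t-1$ pins. The points $x_1,x_{t+1},\dots,x_m$ remain independent and uniform. The random part of $\cG$ now consists of
\begin{itemize}
\item the adjacencies among $x_{t+1},\dots,x_m$, and between these points and $Y'$;
\item the adjacencies between $x_1$ and $x_{t+1},\dots,x_m$;
\item the vector $Z=(A(x_1,y))_{y\in Y'}$.
\end{itemize}
Let $\cF$ be generated by the first two items. This is exactly the observation in (a), with $m-t$ unpinned points, pins $Y'$, and $x_1$ in the role of $x_0$. The event $U=\{Z\ne0\}$ has conditional probability at most $(k+t)p$.

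Put $b=\|g\|_*$, $\xi=g^\flat(x_1)$, and $\bar\xi=\E[\xi\mid\cF]$. The induction hypothesis and \eqref{eq:clip} give
\begin{equation}\label{eq:xibar}
\Var(\bar\xi)\le K(k+t)p\,\|g\|_2\,b\,,\qquad|\E\bar\xi|\le pb\,,
\end{equation}
where the second bound uses $\int g=0$. Writing $g=g^\flat+(g-g^\flat)$ and applying Lemma~\ref{lem:reveal}, we obtain
\begin{equation}\label{eq:pin}
\E\big[\E[g(x_1)\mid\cF,Z]^2\big]\le2K(k+t)p\,\|g\|_2\,b+8b\,\E\big[(|\xi|+|\bar\xi|)\one_U\big]+2p^2b^2\,.
\end{equation}
Here the left side is a variance, because $\int g=0$. The last two terms total at most $18(k+t)pb^2$. Averaging over $x_2,\dots,x_t$ proves (b).

\paragraph{Step 2: numerator and denominator.}
For any bounded $\phi$, apply (b) to $F=B_t\phi$ and substitute into \eqref{eq:parseval}. Use $k+t\le(k+1)t$, Cauchy--Schwarz, and Theorem~\ref{thm:local}(a). The left side of \eqref{eq:parseval} is then at most
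\[
(k+1)p\,\|\phi\|_2^2\bigg\{\sum_{t\ge1}\frac{t^{1+t/2}}{t!}\Big[4K(C\theta L^{1/4})^t+36(C\theta L^{1/2})^t\Big]+\frac{2\delta}p\bigg\},
\]
where $C$ does not depend on $K$. By \eqref{eq:params}, there are $C_0\ge1$ and $n_0$, depending on $\epsilon$ but not on $K$, such that the expression in braces is at most $K/12+C_0$ for $n\ge n_0$. Set $K=12C_0$ and $\alpha=K(k+1)p/6$. Then
\begin{equation}\label{eq:alpha}
\Eo\Big[\Big(N_\phi-\int\phi\Big)^2\one_\cE\Big]\le\alpha\|\phi\|_2^2\,,\qquad\text{and in particular}\qquad\Eo[(\ell-1)^2\one_\cE]\le\alpha\,.
\end{equation}

\paragraph{Step 3: proof of (a).}
Suppose first that $\int\phi=0$. By \eqref{eq:bayes}, with the convention $0/0=0$,
\[
\frac{N_\phi^2}\ell=N_\phi^2+\frac{N_\phi^2}\ell(1-\ell)\le N_\phi^2+\|\phi\|_\infty|N_\phi|\,|\ell-1|\,.
\]
Therefore \eqref{eq:alpha} and Cauchy--Schwarz give
\[
\E\big[\E[\phi(x_0)\mid\cG,S]^2\one_\cE\big]=\Eo\Big[\frac{N_\phi^2}\ell\one_\cE\Big]\le\alpha\|\phi\|_2^2+\alpha\|\phi\|_2\|\phi\|_\infty\,.
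\]
Since $S$ is independent of $x_0$, the contribution of $\cE^c$ is at most $\E[\phi(x_0)^2\one_{\cE^c}]\le\delta\|\phi\|_2^2\le\alpha\|\phi\|_2^2$. The variance in (a) is thus at most $3\alpha\|\phi\|_2\|\phi\|_\infty$.

Centering a general $\phi$ does not increase $\|\phi\|_2$ and at most doubles $\|\phi\|_\infty$. As $6\alpha=K(k+1)p$, this proves (a) and completes the induction.
\end{proof}

\section{The critical window}\label{sec:window}

In this section $p\to0$, $\cG=\sigma(G_m)$, and all estimates are uniform in $m<n$. Write $\psi=\eta_2$, and put
\[
\bar A_{ij}=\frac{A_{ij}-p}{1-p}=qf(x_i,x_j)\,,\qquad\gamma=\E[\psi(x_1,x_2)\mid A_{12}=1]\,.
\]
A given triangle is present with probability $p^3(1+\gamma)$, and $\E[\psi(x_1,x_2)\mid A_{12}]=\gamma\bar A_{12}$. We need the following estimates, which are proved in Appendix~\ref{app:edge}.

\begin{lemma}\label{lem:edge}
We have $\Var(\psi(x_1,x_2)\mid A_{12}=1)\lesssim L^2/d$ and $\gamma=(1+o(1))(e^s-1)\asymp(L^3/d)^{1/2}$. Moreover, $\E[\eta_t(x_1,\dots,x_t)^2\mid A_{12}=1]\to0$ for each fixed $t\ge3$.
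\end{lemma}

\subsection{Reduction to triangles}

We first show that $\ell-1$ is close to the weighted count of signed triangles through $x_0$,
\[
V=\gamma\sum_{1\le i<j\le m}\chi_i\chi_j\bar A_{ij}\,,\qquad\Eo V^2=\binom m2q^3\gamma^2\lesssim p\theta^2L\,.
\]
By passing to subsequences, it suffices to prove Theorem~\ref{thm:kl} in two regimes:
\[
\text{(I)}\quad\theta^2L\to0\,;\qquad\qquad\text{(II)}\quad\lambda=\Theta(1)\text{ and }d=\Theta(L^3)\,.
\]

\begin{lemma}\label{lem:triangle}
In either regime, $\Eo[(\ell-1-V)^2\one_\cE]=o(p\theta^2L)$.
\end{lemma}

\begin{proof}
We begin by sharpening Theorem~\ref{thm:post}(b). Fix $t\ge2$, and let $F$ and $g$ be as there, with $F$ symmetric. For any scale $\kappa=\kappa_n>0$, we claim that
\begin{equation}\label{eq:refined}
\E\|g\|_*^2=O(\kappa),\quad\E F^2=o(\kappa),\quad\E[F^2\mid A_{12}=1]=o(\kappa)\qquad\Longrightarrow\qquad\Post(F)=o(p\kappa).
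\end{equation}
Indeed, average \eqref{eq:xibar} and \eqref{eq:pin} over $x_2,\dots,x_t$, with $k=0$. By Cauchy--Schwarz and $p\to0$, the first and last terms of \eqref{eq:pin} are $o(p\kappa)$, and so is $\E\bar\xi^2$. Also $\E[F^2\one_U]\le tp\,\E[F^2\mid A_{12}=1]=o(p\kappa)$. The middle term is at most
\[
8\big(tp\,\E b^2\big)^{1/2}\Big(\E[F^2\one_U]^{1/2}+\E[\bar\xi^2]^{1/2}\Big)=o(p\kappa),
\]
which proves \eqref{eq:refined}.

Let $F_2=\psi-\gamma\bar A_{12}$, and $F_t=\eta_t$ for $t\ge3$. Since $\bar A_{ij}$ is $\cG$-measurable, the argument for \eqref{eq:parseval} gives
\[
\Eo[(\ell-1-V)^2\one_\cE]\le2\sum_{t=2}^{t_0\wedge m}\frac{(2\lambda)^t}{t!}\Post(F_t)+2\delta\,.
\]
For $t=2$, apply \eqref{eq:refined} with $\kappa=L^3/d$. The first hypothesis follows from Theorem~\ref{thm:local}(a) and $|\gamma\bar A_{12}|^2\lesssim\kappa$. The second holds because $\E F_2^2\le\E\psi^2\lesssim L^2/d$, and the third is Lemma~\ref{lem:edge}. So this term is $o(\lambda^2pL^3/d)=o(p\theta^2L)$.

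In regime (I), the terms $t\ge3$ total $O(p(\theta^2L)^{3/2})$ by \eqref{eq:terms}. In regime (II), we have $\theta^2L=\Theta(1)$. Each fixed term with $t\ge3$ is then $o(p)$, by \eqref{eq:refined} with $\kappa=1$, Theorem~\ref{thm:local}(a), and Lemma~\ref{lem:edge}. Their sum is $o(p)$ by \eqref{eq:terms} and dominated convergence.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:kl}}

Extend $\Phi$ by $\Phi(v)=v^2$ for $v<-1$. For every $\beta>0$ there is $C_\beta$ such that
\begin{equation}\label{eq:Phi}
|\Phi(v')-\Phi(v)|\le\beta v^2+C_\beta(v'-v)^2\qquad\text{for all }v,v'\in\mathbb R\,.
\end{equation}
To see this, note that $\Phi(v)/v^2$ extends continuously to $[-\infty,\infty]$. Hence the first term suffices when $|v'-v|\le\beta'|v|$, for a small enough $\beta'$. Otherwise $v^2+v'^2\le C_\beta(v'-v)^2$. Combining \eqref{eq:Im}, \eqref{eq:Phi}, Lemma~\ref{lem:triangle}, and the bound $|V|\lesssim n^2$ on $\cE^c$, we get
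\[
I_m=\Eo\Phi(V)+o(p\theta^2L).
\]
We now show that in both regimes
\begin{equation}\label{eq:PhiV}
\Eo\Phi(V)=\binom m2p^3\,\Phi(\gamma)+o(p\theta^2L)\,.
\end{equation}

\paragraph{Regime (I).}
A term in the expansion of $\Eo V^4$ vanishes unless each of its vertices occurs at least twice. It then involves $r\le4$ vertices. Since $|\chi_i|,|\bar A_{ij}|\le1$ and $\E|\bar A_{ij}|=2p$, the term is at most $2pq^r\gamma^4$ in absolute value. Thus $\Eo V^4\lesssim p(\lambda\gamma)^4\lesssim p(\theta^2L)^2$, and Cauchy--Schwarz gives $\Eo|V|^3\lesssim p(\theta^2L)^{3/2}$. Now \eqref{eq:PhiV} follows from $|\Phi(v)-v^2/2|\le|v|^3$, together with $\gamma\to0$ and $q/p\to1$.

\paragraph{Regime (II).}
Let $M=\sum_{i<j}S_iS_jA_{ij}$. Any two distinct edges of the RGG are independent, so
\[
\Eo M=\binom m2p^3,\qquad\Eo[M(M-1)]\le n^3p^5+n^4p^6=O(p^2),\qquad\Eo[VM]=\gamma\binom m2p^3 .
\]
It follows that $\Eo(V-\gamma M)^2=\gamma^2\binom m2(q^3-p^3)+O(p^2)=O(p^2)$. By \eqref{eq:Phi}, we may replace $V$ by $\gamma M$ at a cost $o(p)$. Since $|\Phi(\gamma M)-M\Phi(\gamma)|\le2\gamma^2M(M-1)$, we again obtain \eqref{eq:PhiV}.

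\medskip
Summing over $m$ gives $\KL(\PRGG\|\PER)=\binom n3p^3\Phi(\gamma)+o(\lambda^3L^3/d)$. By Lemma~\ref{lem:edge}, we have $\Phi(\gamma)\sim\Phi(e^s-1)=se^s-e^s+1\asymp L^3/d$, and the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:window}}

The idea is that a triangle statistic already accounts for the entire divergence. Define $T$, $\nu_0$, and $\nu_1$ in the two cases by
\begin{align*}
\text{(i)}\quad&T=\Big[\binom n3q^3\Big]^{-1/2}\sum_{i<j<k}\bar A_{ij}\bar A_{ik}\bar A_{jk},&&\nu_0=N(0,1),&&\nu_1=N(\sqrt{4c/3},1);\\
\text{(ii)}\quad&T=\sum_{i<j<k}A_{ij}A_{ik}A_{jk},&&\nu_0=\Poi(\lambda_0^3/6),&&\nu_1=\Poi(e^{s_0}\lambda_0^3/6).
\end{align*}
Under $\PER$, the statistic $T$ converges in law to $\nu_0$; see \cite[Theorem~1]{Janson} for (i) and \cite[Theorem~3.19]{JLR} for (ii). Theorem~\ref{thm:kl} applies in both cases, because $nh(p)\gg\log n$ in case (i). It gives
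\begin{equation}\label{eq:kllimit}
\KL(\PRGG\|\PER)\to\KL(\nu_1\|\nu_0).
\end{equation}

Under $\PRGG$, the mean of $T$ is $[\binom n3q^3]^{1/2}\gamma$ in case (i) and $\binom n3p^3(1+\gamma)$ in case (ii). By Lemma~\ref{lem:edge}, it converges to the mean of $\nu_1$. The variance of $T$ is bounded, for the following reasons. Triangles sharing at most one vertex are independent, by rotation invariance. Each summand has second moment $O(p^3)$, since $\bar A_{ij}^2\le A_{ij}+2p$. Each of the $O(n^4)$ pairs of triangles sharing an edge contributes at most $q^4\E[\bar A_{12}^2\psi^2]\lesssim p^5L^3/d$ in case (i), and at most $p^4\E[A_{12}(1+\psi)^2]\lesssim p^5$ in case (ii).

Consequently the laws of $T$ under $\PRGG$ are tight, and every limit point $\nu$ has the same mean as $\nu_1$. Data processing, lower semicontinuity, and \eqref{eq:kllimit} give $\KL(\nu\|\nu_0)\le\KL(\nu_1\|\nu_0)$. On the other hand, $\log(\mathrm d\nu_1/\mathrm d\nu_0)$ is affine, so
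\[
\KL(\nu\|\nu_0)=\KL(\nu\|\nu_1)+\KL(\nu_1\|\nu_0).
\]
This is the Pythagorean identity of \cite{Csiszar}, and it forces $\nu=\nu_1$. Thus $T$ converges in law to $\nu_1$ under $\PRGG$.

Fix $\beta>0$. Partition $\mathbb R$ into finitely many intervals, each with positive $\nu_0$-mass and $\nu_0$-null endpoints, so that discretization changes $\KL(\nu_1\|\nu_0)$ and $\TV(\nu_1,\nu_0)$ by at most $\beta$. Let $E_i$ be the event that $T$ lies in the $i$th interval, and let $\widetilde\Prob=\sum_i\PRGG(E_i)\,\PER(\cdot\mid E_i)$. The chain rule and \eqref{eq:kllimit} give
\[
\KL(\PRGG\|\widetilde\Prob)=\KL(\PRGG\|\PER)-\sum_i\PRGG(E_i)\log\frac{\PRGG(E_i)}{\PER(E_i)}\le\beta+o(1).
\]
Moreover, $\TV(\widetilde\Prob,\PER)=\frac12\sum_i|\PRGG(E_i)-\PER(E_i)|$ is within $\beta+o(1)$ of $\TV(\nu_1,\nu_0)$. Applying Pinsker's inequality and letting $\beta\downarrow0$ shows that $\TV(\PRGG,\PER)\to\TV(\nu_1,\nu_0)$. Since $\mathrm d\nu_1/\mathrm d\nu_0$ is increasing, a threshold test on $T$ attains this limit. \qed

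\section{Concluding remarks}

\paragraph{Comparison of proof techniques.}
The vertex-by-vertex chain rule follows \cite{BBN,LMSY}, and its expansion in posterior moments is due to \cite{MWX}. In \cite{DMSWXa} those moments are controlled through log-concavity of the law of the Gram matrix, which requires $d>n$. A cavity analysis on locally tree-like graphs gives the constant-degree bound of \cite{LMSY}.

The closest work is \cite{DMSWXb}, and several of our ingredients appear there: the degree truncation, the removal of the edges between a marked vertex and the other arguments of a function, the control of the Bayes denominator by a truncated $\chi^2$-divergence, and hypercontractivity. That paper closes a system of recurrences for multivariate spherical harmonics whose degree and number of variables are bounded. The resulting remainders are of order $o(1/n)$ when $np$ is a power of $n$.

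Our induction instead pins all arguments but one. The statement being propagated then concerns an arbitrary function of a single point, and each pin costs only an additive $O(p)$. This lets us keep interactions up to logarithmic order and iterate to any depth. The product $\|\phi\|_2\|\phi\|_\infty$ in Theorem~\ref{thm:post}(a) also matters. It yields the contraction factor $\theta L^{1/4}$, which vanishes even in the Poisson window, where $\theta L^{1/2}$ does not. Revealing latent variables is a familiar device in Bayesian inference \cite{Montanari}, and induction over worst-case pinnings is standard for spin systems \cite{Weitz}.

\paragraph{Possible extensions.}
Section~\ref{sec:posterior} uses the sphere only through Theorem~\ref{thm:local}. It therefore applies to any symmetric $\{0,1\}$-valued kernel of constant degree for which the same estimates hold.

\paragraph{Remaining questions.}
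We do not determine the detection threshold when $np\to0$, where the formula $(nh(p))^3$ can fail. It would also be interesting to know how far below $d=(nh(p))^2\log n$ triangles continue to give the leading order of the divergence.

\appendix

\section{Proofs of Theorem~\ref{thm:local} and Lemma~\ref{lem:edge}}\label{app:local}

Let $u=\ip x{x'}$ for independent uniform points $x,x'$. We use the standard bound $\E e^{yu}\le e^{y^2/(2d)}$ for real $y$. It implies $0\le\tau\le\sqrt{2L/d}$, so $\tau=o(1)$ and $L\tau\lesssim1$. We regard $\psi=\eta_2$ as a function of $u$. Then $\E\psi=0$, and $|\psi|\le\|f(x,\cdot)\|_2^2\le1/p$. For any function $R$, the inequality $2|\phi(x)\phi(x')|\le\phi(x)^2+\phi(x')^2$ gives
\begin{equation}\label{eq:schur}
\iint|\phi(x)\phi(x')R(\ip x{x'})|\dd x\dd x'\le\|\phi\|_2^2\;\E|R(u)|\,.
\end{equation}

\subsection{Intersection of two caps}

The formula \eqref{eq:deriv} below is the spherical version of a classical Gaussian identity \cite{Plackett}.

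\begin{lemma}\label{lem:caps}
For $|u|<1$,
\begin{equation}\label{eq:deriv}
\psi'(u)=\frac1{2\pi p^2\sqrt{1-u^2}}\Big(1-\frac{2\tau^2}{1+u}\Big)_+^{(d-2)/2}\le\frac{CLe^{2L|u|}}{\sqrt{1-u^2}}\,.
\end{equation}
Consequently $|\psi(u)|\le Cze^{2z}$, where $z=L(|u|+d^{-1/2})$.
\end{lemma}

\begin{proof}
Project a uniform point onto a plane containing $x$ and $x'$. The projection has a uniform angle and an independent radius $\varrho$, with $\Prob(\varrho>y)=(1-y^2)_+^{(d-2)/2}$. Given $\varrho>\tau$, the caps around $x$ and $x'$ become arcs of half-length $\arccos(\tau/\varrho)\le\pi/2$, whose centers are at distance $\arccos u$. Their overlap has length $(2\arccos(\tau/\varrho)-\arccos u)_+$. The measure of the intersection of the caps is therefore
\begin{equation}\label{eq:caps}
p^2(1+\psi(u))=\frac1\pi\int_{\frac12\arccos u}^{\pi/2}\Big(1-\frac{\tau^2}{\cos^2y}\Big)_+^{(d-2)/2}\dd y\,.
\end{equation}
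Differentiating gives the equality in \eqref{eq:deriv}. Put $r=(1-\tau^2)^{(d-2)/2}$. At $u=1$, \eqref{eq:caps} reads
\begin{equation}\label{eq:p}
p=\frac r\pi\int_0^{\pi/2}\Big(1-\frac{\tau^2}{1-\tau^2}\tan^2y\Big)_+^{(d-2)/2}\dd y\,.
\end{equation}
Since $d\tau^2\le2L$, this integrand is at least $1/2$ for $y$ below a small constant multiple of $L^{-1/2}$. Hence $r\lesssim p\sqrt L$. By Bernoulli's inequality, the power in \eqref{eq:deriv} is at most $r^{2/(1+u)}$. For $u\le0$ this is at most $r^2\lesssim Lp^2$. For $u\ge0$ it is $\lesssim Lp^{2/(1+u)}\le Lp^2e^{2Lu}$. This proves \eqref{eq:deriv}.

Integrating gives $|\psi(u)-\psi(0)|\lesssim L|u|e^{2L|u|}$. Since $\E\psi=0$ and $L^2\lesssim d$, it follows that $|\psi(0)|\lesssim L/\sqrt d$, which gives the last assertion.
\end{proof}

\subsection{Second moments and high-order terms}

Integrating out $x_1,\dots,x_t$ gives
\begin{equation}\label{eq:Bt}
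\E(B_t\phi)^2=\iint\phi(x)\phi(x')\,\psi(\ip x{x'})^t\dd x\dd x'\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:local}(b)]
Fix $S\in\cE$. The functions $B_{|J|}\phi(x_J)$ are orthogonal for distinct $J$. Thus \eqref{eq:Bt} and \eqref{eq:schur} bound the second moment over $X$ by
\[
2^{-t_0}\sum_{J\subseteq[m]}2^{|J|}\chi_J^2\,\E(B_{|J|}\phi)^2\le2^{-t_0}\|\phi\|_2^2\;\E\prod_{j\le m}\big(1+2\chi_j^2|\psi(u)|\big).
\]
At most $\Delta$ indices have $S_j=1$. Each gives a factor $1+2|\psi|\le e^{Cz}$, by Lemma~\ref{lem:caps}. Each other index gives a factor $1+2q^2|\psi|\le e^{Cpz}$, because $p|\psi|\le\min\{1,Cze^{2z}\}\lesssim z$. The product is therefore at most $e^{C\Delta z}$. By \eqref{eq:params}, we have $\Delta^2L^2/d\lesssim\theta^2+\Lambda^2L^2/d\lesssim\Lambda$. Hence
\[
\E e^{C\Delta z}\le2\exp\Big(\frac{C\Delta L}{\sqrt d}+\frac{C^2\Delta^2L^2}{2d}\Big)\le e^{C_1\Lambda}
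\]
for some $C_1=C_1(\epsilon)$. The claim follows with $t_0=\lceil(C_1+10)\Lambda/\log2\rceil$.
\end{proof}

For $1\le t\le t_0$ we have $tL^2\lesssim d$. Lemma~\ref{lem:caps} and Cauchy--Schwarz then give
\begin{equation}\label{eq:psimom}
\|\psi\|_t\le C\|z\|_{2t}\|e^{2z}\|_{2t}\lesssim L\sqrt{t/d}\;e^{4tL^2/d}\lesssim L\sqrt{t/d}\lesssim1\,.
\end{equation}
Together with \eqref{eq:Bt} and \eqref{eq:schur}, this proves the first bound in Theorem~\ref{thm:local}(a).

\subsection{Bound on the sections}

Let $\Pi_j$ be the orthogonal projection onto spherical harmonics of degree $j$. For $j\ge1$ this space has dimension $D_j=\binom{d+j-2}j+\binom{d+j-3}{j-1}$, which increases in $j$ and is at least $(d/j)^j$. We use two classical facts.
\begin{itemize}
\item By the Funk--Hecke theorem, $B_1$ acts on harmonics of degree $j$ as a scalar $\rho_j$, and $\|\Pi_jf(x,\cdot)\|_2^2=D_j\rho_j^2$. Here $\rho_0=0$.
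\item By hypercontractivity \cite{Beckner}, a spherical harmonic $P$ of degree $j$ satisfies $\|P\|_r\le(r-1)^{j/2}\|P\|_2$ for all $r\ge2$.
\end{itemize}
Part (a) of the next lemma is the usual level-$j$ inequality; see \cite[Chapter~9]{ODonnell} for the cube and \cite{KR} for the sphere.

\begin{lemma}\label{lem:harm}
For $j\ge1$ and $H\ge0$, let $\omega_j(H)=[e(1+2H/j)]^j$.
\begin{enumerate}
\item[(a)] If $\|w\|_1\le b$ and $\|w\|_2^2\le b^2e^H$, then $\|\Pi_jw\|_2^2\le b^2\omega_j(H)$.
\item[(b)] A spherical harmonic $P$ of degree $j$ satisfies $\|P\|_*^2\le4\omega_j(2L)\|P\|_2^2$.
\item[(c)] We have $\rho_j^2\le4(j/d)^j\omega_j(L)$. If $j_0$ is an integer with $1\le j_0\le d^{3/4}$, then $\rho_j^2\le p^{-1}d^{-j_0/4}$ for all $j\ge j_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r=2+2H/j$ we have $(r-1)^je^{2H/r}\le\omega_j(H)$. Duality and H\"older's inequality give
\[
\|\Pi_jw\|_2\le(r-1)^{j/2}\|w\|_{r/(r-1)}\le(r-1)^{j/2}\|w\|_1^{1-2/r}\|w\|_2^{2/r},
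\]
which proves (a). For (b), take $H=2L$ and truncate $P$ at height $b=p^{-2/r}\|P\|_r$. Since $\|P\one\{|P|>b\}\|_2^2\le b^{2-r}\|P\|_r^r=p^2b^2$, we get $\|P\|_*^2\le4b^2\le4(r-1)^je^{2H/r}\|P\|_2^2$. For (c), note that $\|f(x,\cdot)\|_1\le2$ and $\|f(x,\cdot)\|_2^2\le1/p$. By (a), $D_j\rho_j^2\le\min\{4\omega_j(L),1/p\}$. It remains to use $D_j\ge(j/d)^{-j}$ and $D_j\ge D_{j_0}\ge d^{j_0/4}$.
\end{proof}

\begin{proof}[Proof of the second bound in Theorem~\ref{thm:local}(a)]
Normalize $\|\phi\|_2=1$. The section is $g=B_1w$, where $w(x)=\phi(x)\prod_{i=2}^tf(x,x_i)$. We have $\E\|w\|_2^2\le p^{-t}$. Also $|f|\le f+2$, so \eqref{eq:schur} and \eqref{eq:psimom} give $\E\|w\|_1^2\le\E(4+\psi)^{t-1}\le C^t$. Applying Lemma~\ref{lem:harm}(a) with $b^2=\|w\|_1^2+p^t\|w\|_2^2$ and $H=tL$, we obtain
\begin{equation}\label{eq:wj}
\E\|\Pi_jw\|_2^2\le C^t\omega_j(tL)\,.
\end{equation}
Let $j_0=\lceil8tL\rceil$. By \eqref{eq:params}, $j_0\lesssim d^{2/3}$, so $j_0\le d^{3/4}$. The triangle inequality, Cauchy--Schwarz, and Lemma~\ref{lem:harm}(b) give
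\[
\|g\|_*^2\le8\sum_{j=1}^{j_0}2^j\omega_j(2L)\|\Pi_jg\|_2^2+2p^{-2}\sum_{j>j_0}\|\Pi_jg\|_2^2\,.
\]
We show that each of three ranges of $j$ contributes at most $(CtL^3/d)^{t/2}$ in expectation.

\paragraph{Range $j\le t/2$.}
Here $2^j\omega_j(2L)\le(CL)^{t/2}$. The claim follows from the bound $\E\|g\|_2^2\le(CtL^2/d)^{t/2}$ proved above.

\paragraph{Range $t/2<j\le j_0$.}
Here $j\lesssim tL$ and $t<2j$, so $(1+L/j)^2(j+tL)\lesssim tL+L^3/j$. Since $\Pi_jg=\rho_j\Pi_jw$, Lemma~\ref{lem:harm}(c) and \eqref{eq:wj} bound the expectation of the $j$th term by
\[
C^t\Big[C\Big(1+\frac Lj\Big)^2\frac{j+tL}d\Big]^j\le C^t\Big[\Big(\frac{CtL}d\Big)^j+\Big(\frac{CL^3}{jd}\Big)^j\Big].
\]
Since $tL/d\lesssim d^{-1/3}$, the first terms in the bracket sum to at most $2(CtL/d)^{t/2}$. Since $L^3\lesssim d$, the second terms sum to at most
\[
(CL^3/d)^{t/2}\sum_{j\ge1}\max\{1,CL^3/d\}^j\,j^{-j}\lesssim(CL^3/d)^{t/2}.
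\]

\paragraph{Range $j>j_0$.}
By Lemma~\ref{lem:harm}(c), the contribution is at most
\[
2p^{-3}d^{-j_0/4}\,\E\|w\|_2^2\le2e^{4tL}d^{-2tL}\le2d^{-t/2},
\]
because $d\ge e^4$ and $L\ge\log2>1/2$.
\end{proof}

\subsection{Interactions conditioned on an edge}\label{app:edge}

\begin{proof}[Proof of Lemma~\ref{lem:edge}]
The density of $u$ is proportional to $(1-u^2)^{(d-3)/2}$. It is log-concave, and hence so is its tail function. Thus, for $y\ge0$,
\[
\Prob(u\ge\tau+y\mid u\ge\tau)\le\Prob(u\ge y\mid u\ge0)\le2e^{-dy^2/2}.
\]
By \eqref{eq:deriv}, $L\tau\lesssim1$, and $\tau\le1/2$, we have $0\le\psi(u)-\psi(\tau)\lesssim L(u-\tau)e^{2L(u-\tau)}$ for $u\ge\tau$. Therefore $\E[(\psi(u)-\psi(\tau))^2\mid u\ge\tau]\lesssim L^2/d$. This proves the variance bound. Together with $|\psi(0)|\lesssim L/\sqrt d$, it also gives
\[
\gamma=\int_0^\tau\psi'(u)\dd u+O(L/\sqrt d)\,.
\]

Put $a=\tau\sqrt d$. Then $a\to\infty$, because $p\to0$ and $\sqrt d\,u$ is asymptotically standard normal. Also $a^4/d\lesssim L^2/d\to0$. Rescaling $y$ by $1/a$ in \eqref{eq:p} and using dominated convergence gives $p\sim e^{-a^2/2}/(a\sqrt{2\pi})$, and so $a^2\sim2L$. By \eqref{eq:deriv}, $\psi'(u)\sim a^2e^{a^2u}$ uniformly on $[0,\tau]$. The integral is therefore asymptotic to $e^{a^2\tau}-1$. Since $a^2\tau\sim s=O(1)$ and $L/\sqrt d=o(s)$, we conclude that $\gamma\sim e^s-1\asymp s$.

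Finally, fix $t\ge3$ and let $w=f(x,\cdot)f(x',\cdot)$. Given $A_{12}=1$, the pair $(x_1,x_2)$ has density $1+f$. Hence
\[
\E[\eta_t^2\mid A_{12}=1]=\E_{x,x'}\big[\psi^{t-2}\big(\psi^2+\ip w{B_1w}\big)\big].
\]
We have $\|w\|_1\le4+\psi$ and $\|w\|_2^2\le p^{-4}$, and $4+\psi\ge3$. Lemma~\ref{lem:harm}(a) and (c), with $H=4L$ and $j_0=\lceil L\rceil$, give
\[
|\ip w{B_1w}|\le\sum_{j\ge1}|\rho_j|\,\|\Pi_jw\|_2^2\le(4+\psi)^2\sum_{j=1}^{j_0}\Big(\frac{CL^3}{j^2d}\Big)^{j/2}+p^{-9/2}d^{-L/8}\lesssim(4+\psi)^2.
\]
Thus $\E[\eta_t^2\mid A_{12}=1]\lesssim\E[|\psi|^{t-2}(1+\psi^2)]$, which tends to zero by \eqref{eq:psimom}.
\end{proof}

\section*{Declaration of AI use}
The proofs and the text of this paper were produced by an AI system.

\end{document}
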